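\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\IC}{\mathbf{C}}
\newcommand{\IR}{\mathbf{R}}
\newcommand{\IQ}{\mathbf{Q}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Exceptional Isogenies of Prescribed Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any prime $\ell$, we show that two non-isogenous elliptic curves over a
number field are linked by an isogeny of $\ell$-power degree modulo
infinitely many primes. In fact, the modular polynomial of level $N$ takes an
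$S$-unit value at their $j$-invariants for only $O((\log\log X)^9)$ levels
$N\le X$. A companion result for special divisors on orthogonal Shimura
varieties leaves $O(\log^*X)$ exceptions.
\end{abstract}
\maketitle

\section{Introduction}

The modular polynomial $\Phi_N$ of level $N\ge1$ has integer coefficients and
satisfies
\[
\Phi_N(j(E),Y)=\prod_G\bigl(Y-j(E/G)\bigr)
\]
for every elliptic curve $E$ in characteristic zero. Here $G$ runs over the
$\psi(N)=N\prod_{p\mid N}(1+1/p)$ cyclic subgroups of $E$ of order $N$.

Let $E_1$ and $E_2$ be elliptic curves over a number field $K$ that are not
isogenous over $\overline K$, and let $j_1,j_2$ be their $j$-invariants. Then
$\Phi_N(j_1,j_2)\ne0$. If a prime of good reduction divides this number, then
the two reductions are linked by an isogeny of degree $N$. Isogenies between
reductions are always taken over an algebraic closure of the residue field.

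Charles \cite{Charles} proved that the reductions are isogenous for infinitely
many primes. Can the degree of the isogeny be confined to a given thin set,
such as the powers of $2$? Charles's argument discards a set of levels that is
controlled only through its density, so it does not apply to a geometric
progression. We answer the question by showing that hardly any level needs to
be discarded.

For a place $w$ of $K$ let $|\cdot|_w$ extend the usual or $p$-adic absolute
value on $\IQ$, and put $d_w=[K_w:\IQ_w]/[K:\IQ]$. Let $S$ be a finite set of
places that contains the Archimedean ones and those where $j_1$ or $j_2$ is not
integral.

\begin{theorem}\label{thm:ell}
Let $\epsilon>0$. The inequality
\[
\sum_{w\notin S}d_w\log|\Phi_N(j_1,j_2)|_w^{-1}\ \ge\ (6-\epsilon)\,\psi(N)\log N
\]
holds for all $N\le X$ with $O((\log\log X)^9)$ exceptions. In particular,
$\Phi_N(j_1,j_2)$ is an $S$-unit for only $O((\log\log X)^9)$ levels $N\le X$.
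\end{theorem}

The constant $6$ is optimal. The implied constants depend on $E_1,E_2,K,S$ and
$\epsilon$.

\begin{corollary}\label{cor:thin}
Let $\cN$ be a set of positive integers such that
$\#(\cN\cap[1,X])/(\log\log X)^9$ is unbounded as $X\to\infty$. Then there are
infinitely many primes of $K$ at which the reductions of $E_1$ and $E_2$ are
linked by an isogeny with degree in $\cN$.
\end{corollary}

One may take for $\cN$ the powers of a fixed prime, the factorials, or the
values of a non-constant polynomial with positive integer coefficients.

The proof also bears on integral points in an isogeny class. Habegger
\cite{Habegger} showed that $j-\alpha$ is a unit for only finitely many
singular moduli $j$ when $\alpha$ is a fixed algebraic number. Herrero,
Menares and Rivera-Letelier \cite{HMRL} treated singular moduli that are
$S$-units. Schmid \cite{Schmid} let $j$ vary in an isogeny class without
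complex multiplication and proved finiteness for units when $\alpha$ is a
singular modulus. In the next statement $j_2$ need not be singular.

\begin{corollary}\label{cor:class}
Suppose that $E_1$ has no complex multiplication. Consider the $j$-invariants
$j$ of curves isogenous to $E_1$ for which $j-j_2$ is a unit outside the places
above $S$. Those with $[K(j):K]\le X$ form $O((\log\log X)^9)$ Galois orbits
over $K$.
\end{corollary}

We expect only finitely many exceptions in Theorem \ref{thm:ell} and
Corollary \ref{cor:class}, but we do not prove this. A single point of the
Hecke orbit of $j_1$ could lie about as close to $j_2$ as Liouville's inequality
permits. At an Archimedean place, ruling this out requires a lower bound for a
bilinear form in the periods of $E_1$ and $E_2$. The theory of linear forms in
elliptic logarithms supplies one only if one of the curves has complex
multiplication.

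Our second theorem concerns higher dimensions. Let $(L,Q)$ be a maximal even
lattice of signature $(b,2)$ with $b\ge3$. Let $\cM$ be the integral model over
$\IZ$ of the associated GSpin Shimura variety \cite{AGHMP}. It carries special
divisors $\cZ(m)$ for $m\ge1$. They parametrize Kuga--Satake abelian varieties
together with a special endomorphism whose square is $m$. We write $\log^*X$
for the number of times the logarithm must be applied to $X$ to reach a value
at most $1$.

\begin{theorem}\label{thm:gspin}
Let $\cY\in\cM(\mathcal O_K)$ be a point whose generic fiber lies on no
$\cZ(m)$. Let $S$ be any finite set of primes of $K$. For all $m\le X$ with
$O(\log^*X)$ exceptions, $\cY$ meets $\cZ(m)$ at a prime outside $S$.
\end{theorem}

For example, consider a K3 surface with potentially good reduction everywhere,
geometric Picard rank one, and degree $2d$ with $d$ squarefree. It defines such
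a point $\cY$ after a finite extension of $K$. By \cite{MP}, meeting $\cZ(m)$
at a large prime means that the reduction has a geometric divisor class of
self-intersection $-2m$ orthogonal to the polarization. So the Picard rank
jumps at infinitely many primes even if the self-intersection of the new class
is required to be, say, $-2^k$ for some $k$.

Shankar, Shankar, Tang and Tayou \cite{SSTT}, building on \cite{Charles} and
\cite{ST}, proved that $\cY$ meets the union of the $\cZ(m)$ at infinitely many
primes. Their local estimates average over $m$, which may be restricted to a
fixed multiple of the squares. Tayou \cite{Tayou} removed the hypothesis of
good reduction from their theorem; we keep it in Theorem \ref{thm:gspin} but do
not need it in Theorem \ref{thm:ell}. In characteristic $p$, Jiang and Shankar
\cite{JS} recently obtained an $S$-integrality theorem for ordinary families
that applies to thin sequences of $m$.

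As in \cite{Habegger} and \cite{Charles}, we play the growth of a height
against equidistribution and an estimate for the closest points. The height
estimates are due to Cohen \cite{Cohen} and Autissier \cite{Autissier} for
Theorem \ref{thm:ell}, and come from \cite{SSTT} for Theorem \ref{thm:gspin}.
From \cite{SSTT} we also take the idea of applying a Liouville-type bound to a
short lattice vector. The new step is Lemma \ref{lem:gap}, which treats all
levels between $(\log X)^8$ and $X$ at once. The harmful approximations in this
range are so precise that Cramer's rule loses almost nothing. They therefore
lie in a single flag of rational subspaces, and only the shortest vectors of
each subspace can matter.

\section{Lattice Points near the Kernel of a Linear Form}

In this section we fix an integer $b\ge2$ and set
\[
\begin{array}{lll}
D(m)=\psi(m),&\theta(X)=\log\log(16X)&\text{if }b=2,\\[2pt]
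D(m)=m^{b/2},&\theta(X)=1&\text{if }b\ge3.
\end{array}
\]
So $D(m)\ge m^{b/2}$ in both cases. We write $\log^+t=\log\max\{1,t\}$.

A set of positive integers is called \emph{sparse} if it has
$O(\theta(X)^{3b+3})$ elements in $[(\log X)^8,X]$ for all large $X$. Two
iterations of $X\mapsto(\log X)^8$ take a large $X$ below $\log X$. Thus
$O(\log^*X)$ such intervals cover $[1,X]$ up to a bounded set. It follows that
the number of elements up to $X$ in a sparse set is
\begin{equation}\label{eq:sparse}
O((\log\log X)^9)\ \text{ if }b=2,\qquad O(\log^*X)\ \text{ if }b\ge3.
\end{equation}

We call a function $f\ge0$ \emph{negligible} if
$\{m:f(m)\ge\epsilon D(m)\log m\}$ is sparse for every $\epsilon>0$. Finite
sums and constant multiples of negligible functions are negligible. To see that
$f$ is negligible it suffices to find, for each $\eta>0$, a negligible $g$ with
$f(m)\le\eta D(m)\log m+g(m)$ for all large $m$.

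We begin with a count that is uniform in the lattice.

\begin{lemma}\label{lem:count}
Let $Q$ be a positive definite quadratic form on a non-zero lattice of rank at
most $b+1$, with minimum $\mu$. Let $T\ge1$. There are $O(T^{(b+1)/2})$ lattice
vectors with $Q(v)\le T\mu$, and $O(T^{b/2-1/6})$ with $Q(v)=T\mu$. The implied
constants depend only on $b$.
\end{lemma}
\begin{proof}
In a Minkowski reduced basis, a vector with $Q(v)\le T\mu$ has coordinates
$O(T^{1/2})$. This gives the first bound. The second is clear in rank one. In
higher rank we fix all but two coordinates, which can be done in
$O(T^{(b-1)/2})$ ways. The remaining two lie on an ellipse, possibly reduced to
a point, and in a square of side $O(T^{1/2})$. By Jarn\'{\i}k's theorem on
strictly convex curves \cite{Jarnik} there are $O(T^{1/3})$ choices for them.
\end{proof}

Let $\Lambda$ be a lattice of rank $r$ with $1\le r\le b+2$, equipped with a
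quadratic form $Q:\Lambda\to\IZ$. We consider an \emph{injective} homomorphism
$\lambda$ on $\Lambda$ of one of the following two kinds.
\begin{enumerate}
\item[(A)] The target is $\IC$, and $Q+\kappa|\lambda|^2$ is positive definite
on $\Lambda\otimes\IR$ for some $\kappa>0$.
\item[(F)] The target is $\IC_p^s$ with the maximum norm, and $Q$ is positive
definite. Here we put $\kappa=0$.
\end{enumerate}
We define a Euclidean norm and a measure of proximity by
\[
\|v\|^2=Q(v)+\kappa|\lambda(v)|^2,\qquad u(v)=-\log|\lambda(v)|.
\]
Constants may now depend on $b,\Lambda,Q,\lambda$ and $\kappa$.

\begin{lemma}\label{lem:cramer}
There is $c_1\ge1$ such that the following holds for all large $R$. Let
$v_1,\dots,v_t\in\Lambda$ be linearly independent with $\|v_i\|\le R$ and
$u(v_i)\ge U$. Let $V$ be their real span.
\begin{enumerate}
\item[(i)] Any non-zero $v\in V\cap\Lambda$ with $\|v\|\le R$ satisfies
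$u(v)\ge U-c_1\log R$.
\item[(ii)] If $U\ge2c_1\log R$, then $t\le b+1$ and $Q(x)\ge\|x\|^2/2$ for all
$x\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $c_1=r+2$. Cramer's rule gives $av=\sum a_iv_i$ with integers $a\ne0$
and $a_i$, all of modulus at most $R^{r+1}$. Note that $|a|_p\ge R^{-r-1}$. In
both cases (A) and (F) we get $|\lambda(v)|\le rR^{r+1}e^{-U}$, and (i)
follows.

Fix a non-zero $v_0\in\Lambda$. If $t=b+2$, then $t=r$ and $v_0\in V$. Under
the hypothesis of (ii), part (i) yields $u(v_0)\ge c_1\log R$. This is false
for large $R$, so $t\le b+1$.

The last claim is trivial in case (F). In case (A) write $x=\sum x_iv_i$. As
$v_1\wedge\dots\wedge v_t$ is a non-zero element of the lattice
$\bigwedge^t\Lambda$, we have $|x_i|\ll R^{t-1}\|x\|$. Hence
$|\lambda(x)|\ll R^{r}e^{-U}\|x\|\le R^{-1}\|x\|$, and so
$\kappa|\lambda(x)|^2\le\|x\|^2/2$.
\end{proof}

The vectors of norm $m$ that are very close to the kernel of $\lambda$ are
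accounted for by
\[
P(m)=\sum_{\substack{v\in\Lambda,\ Q(v)=m\\ u(v)\ge2c_1\log m}}u(v).
\]
The sum is finite, as the vectors in it satisfy $\|v\|^2\le m+\kappa$.

\begin{lemma}\label{lem:gap}
Suppose that
\begin{equation}\label{eq:liouville}
u(v)\ll\theta(m)\,m^{b/2}\log(2m)\quad\text{whenever }m=Q(v)\ge1.
\end{equation}
Then $P$ is negligible.
\end{lemma}
\begin{proof}
Fix $\epsilon>0$ and let $X$ be large. Call $m\in[(\log X)^8,X]$ exceptional if
$P(m)\ge\epsilon m^{b/2}\log m$. We must show that there are
$O(\theta(X)^{3b+3})$ exceptional $m$.

By Lemma \ref{lem:cramer}(ii) with $R=m$, the vectors occurring in $P(m)$ span
a positive definite space of dimension at most $b+1$. Since $Q$ takes integer
values, Lemma \ref{lem:count} bounds their number by $O(m^{b/2-1/6})$. Those
with $u(v)\le m^{1/7}$ thus contribute $o(m^{b/2})$. So an exceptional $m$
satisfies
\begin{equation}\label{eq:deep}
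\sum_{Q(v)=m,\ u(v)>m^{1/7}}u(v)\ \ge\ \frac\epsilon2\,m^{b/2}\log m .
\end{equation}

We collect the vectors in these sums in the finite set
\[
\cV=\{v\in\Lambda:\ (\log X)^8\le Q(v)\le X,\ u(v)>Q(v)^{1/7}\},
\]
which we may assume to be non-empty. Each $v\in\cV$ has $\|v\|\le X$ and
\[
u(v)>(\log X)^{8/7}\ge2c_1\log X .
\]
Put $V_0=0$. As long as $\cV\not\subset V_{i-1}$, choose
$v_i\in\cV\smallsetminus V_{i-1}$ with $U_i=u(v_i)$ maximal, and put
$V_i=V_{i-1}+\IR v_i$. This produces a flag $V_1\subset\dots\subset V_t$ with
$\cV\subset V_t$ and $U_1\ge\dots\ge U_t$. By Lemma \ref{lem:cramer}(ii) with
$R=X$ we have $t\le b+1$, and $Q\ge\|\cdot\|^2/2$ on $V_t$.

Let $\mu_i\ge1$ be the minimum of $Q$ on the non-zero vectors of
$V_i\cap\Lambda$, attained at $v_i'$. Then $\mu_i\le Q(v_1)\le X$, so
$\|v_i'\|^2\le2X\le X^2$. Lemma \ref{lem:cramer}(i) gives
$u(v_i')\ge U_i-c_1\log X\ge U_i/2$. We apply (\ref{eq:liouville}) to $v_i'$
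and obtain
\begin{equation}\label{eq:Ui}
U_i\ll\theta(X)\,\mu_i^{b/2}\log(2\mu_i).
\end{equation}

Let $n_i(m)$ count the $v\in V_i\cap\Lambda$ with $Q(v)=m$. By construction,
$u(v)\le U_i$ for all $v\in\cV\smallsetminus V_{i-1}$. So the left side of
(\ref{eq:deep}) is at most $\sum_in_i(m)U_i$. For an exceptional $m$ there is
therefore an $i$ with $n_i(m)U_i\gg\epsilon m^{b/2}\log m$. In particular, $m$
is a value of $Q$ on $V_i\cap\Lambda$ and $m\ge\mu_i$. Lemma \ref{lem:count}
and (\ref{eq:Ui}) now yield
\[
\epsilon\,m^{b/2}\log m\ll(m/\mu_i)^{b/2-1/6}\,\theta(X)\,\mu_i^{b/2}\log(2\mu_i).
\]
Hence $m\le T\mu_i$ with $T\ll_\epsilon\theta(X)^6$. By Lemma \ref{lem:count}
the form $Q$ takes $O(T^{(b+1)/2})$ such values on $V_i\cap\Lambda$. We
conclude by summing over $i$.
\end{proof}

At finite places we also need to know that lattice points do not concentrate
near the kernel.

\begin{lemma}\label{lem:siegel}
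Let $\Lambda_1$ be a lattice of rank $r\le b+2$ with a positive definite form
$Q:\Lambda_1\to\IZ$, and let $p$ be a prime. If $b=2$ and $r=4$, suppose that
$\Lambda_1\otimes\IZ_q\cong(\mathrm M_2(\IZ_q),\det)$ for all primes $q\ne p$.
Let $\Lambda_1\supset\Lambda_2\supset\cdots$ be sublattices of $p$-power index
with intersection $0$. Let $r_n(m)$ count the $v\in\Lambda_n$ with $Q(v)=m$.
Then
\[
r_1(m)\ll D(m)\quad\text{and}\quad
\lim_{n\to\infty}\limsup_{m\to\infty}\frac{r_n(m)}{D(m)}=0 .
\]
\end{lemma}
\begin{proof}
If $r\le b+1$, then $r_1(m)=o(D(m))$ by Lemma \ref{lem:count}. So let $r=b+2$.
Siegel's formula and the standard bounds for coefficients of cusp forms, see
Chapter 11 of \cite{Iwaniec}, give for fixed $n$
\[
r_n(m)=c_2\,m^{b/2}\prod_q\beta_q(n,m)+o(m^{b/2}).
\]
Here $\beta_q(n,m)$ is the density of $Q=m$ on $\Lambda_n\otimes\IZ_q$. We
compute it with the Haar measure that gives $\Lambda_1\otimes\IZ_q$ mass $1$,
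so $c_2$ does not depend on $n$.

The factors with $q\ne p$ do not depend on $n$ either. Their product is bounded
if $r\ge5$. If $r=4$, each equals $(1-q^{-2})\sum_{q^i\mid m}q^{-i}$, so their
product is at most $\psi(m)/m$.

It remains to treat $p$. Put $M=\Lambda_n\otimes\IZ_p$ and
$d=[\Lambda_1:\Lambda_n]$. Let $\chi$ be a character of $\IQ_p$ with kernel
$\IZ_p$. Then
\[
\beta_p(n,m)=\int_{\IQ_p}I(t)\chi(-tm)\,dt,\qquad I(t)=\int_M\chi(tQ(v))\,dv .
\]
Clearly $|I(t)|\le1/d$. Let $M^\vee$ be the dual lattice. On expanding the
square and integrating out one variable we find
\[
|I(t)|^2\le\vol(M)\vol(t^{-1}M^\vee)=|t|_p^{-r}\vol(M)\vol(M^\vee).
\]
The last product of volumes is independent of $n$. Therefore
\[
\beta_p(n,m)\ll\int_{\IQ_p}\min\{1/d,|t|_p^{-r/2}\}\,dt\ll d^{2/r-1}\le d^{-1/2},
\]
uniformly in $m$ and $n$. The lemma follows because $d\to\infty$ with $n$.
\end{proof}

We can now deal with lifts of homomorphisms. Let $F$ be a finite extension of
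$\IQ_p$. Let $W$ be the ring of integers in the completion of its maximal
unramified extension, with uniformizer $\pi$ and $e=\ord_\pi p$. Let $A$ and
$A'$ be abelian schemes over $W$.

\begin{lemma}\label{lem:lift}
Let $\Lambda_1$ be a subgroup of $\Hom_{W/\pi}(A,A')$ with a form $Q$ as in
Lemma \ref{lem:siegel}. Let $\Lambda_n$ consist of those elements that lift to
$W/\pi^n$. Suppose that $n(v)=\sup\{n:v\in\Lambda_n\}$ is finite for $v\ne0$,
and that
\[
n(v)\ll\theta(m)\,m^{b/2}\log(2m)\quad\text{with }m=Q(v).
\]
Then $m\mapsto\sum_{Q(v)=m}n(v)$ is negligible.
\end{lemma}
\begin{proof}
We may assume $\Lambda_1\ne0$. Each $\Lambda_n$ has $p$-power index in
$\Lambda_1$ by Lemma 1.1.3 of \cite{Katz}. Put $\Lambda=\Lambda_{2e}$.

The ideal $p^2W$ has topologically nilpotent divided powers. So each
$v\in\Lambda$ induces a map
$H^1_{\mathrm{dR}}(A'/W)\to H^1_{\mathrm{dR}}(A/W)$, additively in $v$. Let
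\[
\lambda(v)\in\Hom_W\bigl(\mathrm{Fil}^1H^1_{\mathrm{dR}}(A'/W),\,
H^1_{\mathrm{dR}}(A/W)/\mathrm{Fil}^1\bigr)\cong W^s\subset\IC_p^s
\]
be the resulting map. By the theorems of Serre--Tate and Grothendieck--Messing
\cite{Messing}, $v$ lifts to $W/\pi^n$ for $n\ge2e$ if and only if
$\lambda(v)\equiv0\pmod{\pi^n}$. Thus $u(v)=n(v)(\log p)/e$ on $\Lambda$. In
particular $\lambda$ is injective, we are in case (F), and
(\ref{eq:liouville}) holds.

For any fixed $n\ge2e$ we have
\[
\sum_{Q(v)=m}n(v)\le n\,r_1(m)+\frac e{\log p}\bigl(2c_1r_n(m)\log m+P(m)\bigr).
\]
Let $\eta>0$. By Lemma \ref{lem:siegel} we can choose $n$ so that the terms
involving $r_1$ and $r_n$ add up to at most $\eta D(m)\log m$ for large $m$.
Finally, $P$ is negligible by Lemma \ref{lem:gap}.
\end{proof}

\section{Values of Modular Polynomials}

In this section $b=2$. Our assertions are insensitive to a finite extension of
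$K$, so we assume that $E_1$ and $E_2$ are semistable. We extend each
$|\cdot|_w$ to $\overline K$ and define
\[
\delta_w(N)=\sum_G\log^+|j(E_1/G)-j_2|_w^{-1},
\]
where $G$ runs over the cyclic subgroups of order $N$. Let $\delta_w'(N)$ be
the same sum over all subgroups of order $N$. There are
$\sum_{d\mid N}d\ll N\theta(N)$ of these. Both collections are Galois stable,
so the sums do not depend on the chosen extension.

Let $h$ be the absolute logarithmic Weil height and $h_F$ the stable Faltings
height. They are related by $h(j(E))=12h_F(E)+O(\log(2+h(j(E))))$, see
Proposition 2.1 of \cite{Silverman}. An isogeny of degree $N$ changes $h_F$ by
at most $\frac12\log N$. Hence $h(j(E_1/G)-j_2)\ll\log(2N)$ for every $G$ of
order $N$. As $h(\alpha)=h(1/\alpha)$, we obtain the Liouville-type bound
\begin{equation}\label{eq:trivial}
\delta_w(N)\le\delta_w'(N)\ll N\theta(N)\log(2N).
\end{equation}

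The average of $h_F(E_1/G)$ over the cyclic $G$ of order $N$ is
$(\frac12+o(1))\log N$, by Th\'eor\`eme 3.2 of \cite{Autissier}; see also
\cite{Cohen}. Therefore
\begin{equation}\label{eq:global}
\sum_wd_w\delta_w(N)=\sum_{G\text{ cyclic}}h\bigl(j(E_1/G)-j_2\bigr)
=(6+o(1))\,\psi(N)\log N .
\end{equation}
We will show that each single $\delta_w$ is negligible.

\begin{lemma}\label{lem:arch}
If $w$ is Archimedean, then $\delta_w$ is negligible.
\end{lemma}
\begin{proof}
We embed $\overline K$ in $\IC$ according to $w$ and write $j_i=j(\tau_i)$ with
$y_i=\operatorname{Im}\tau_i>0$. Take $\Lambda=\mathrm M_2(\IZ)$ and $Q=\det$.
For $\gamma=(\gamma_{ik})\in\Lambda$ put
\[
\lambda(\gamma)=\gamma_{11}\tau_1+\gamma_{12}-\tau_2(\gamma_{21}\tau_1+\gamma_{22}).
\]
Define $\lambda'$ in the same way with $\overline{\tau_2}$ in place of
$\tau_2$. A computation gives $|\lambda'|^2-|\lambda|^2=4y_1y_2\det$. So
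\[
\det+\frac{|\lambda|^2}{2y_1y_2}=\frac{|\lambda|^2+|\lambda'|^2}{4y_1y_2}
\]
is positive definite. A non-zero $\gamma$ with $\lambda(\gamma)=0$ would have
positive determinant and satisfy $\gamma\tau_1=\tau_2$. This is impossible, as
the curves are not isogenous. So we are in case (A).

Suppose $\det\gamma=N\ge1$. Then $j(\gamma\tau_1)=j(E_1/G)$ for some $G$ of
order $N$. We have $|\gamma\tau_1-\tau_2|\ll|\lambda(\gamma)|$, because
$|\gamma_{21}\tau_1+\gamma_{22}|\gg1$. If $u(\gamma)$ is large, this gives
$|j(E_1/G)-j_2|\ll|\lambda(\gamma)|$. Thus (\ref{eq:liouville}) follows from
(\ref{eq:trivial}), and $P$ is negligible by Lemma \ref{lem:gap}.

Let $\rho>0$ be small. Let $\Gamma_\rho$ be the set of cyclic $G$ of order $N$
with $|j(E_1/G)-j_2|<\rho$. Distinct subgroups correspond to distinct cosets
$\mathrm{SL}_2(\IZ)\gamma$ of matrices of determinant $N$. The function $j-j_2$
vanishes to order at most $3$ at $\tau_2$. So for $G\in\Gamma_\rho$ the coset
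contains a $\gamma$ with
\[
|\gamma\tau_1-\tau_2|\le y_2/2\quad\text{and}\quad
|\gamma\tau_1-\tau_2|^3\ll|j(E_1/G)-j_2| .
\]
For this matrix
$|\gamma_{21}\tau_1+\gamma_{22}|^2=Ny_1/\operatorname{Im}(\gamma\tau_1)\ll N$,
and so $|\lambda(\gamma)|\ll\sqrt N\,|\gamma\tau_1-\tau_2|$. It follows that
$\log|j(E_1/G)-j_2|^{-1}\le3u(\gamma)+O(\log N)$ for $N\ge2$. We sum over $G$
and get
\[
\delta_w(N)\le\psi(N)\log(1/\rho)+c_3\,\#\Gamma_\rho\log N+3P(N),
\]
with $c_3$ independent of $\rho$ and $N$.

Hecke points are equidistributed with respect to the hyperbolic measure
\cite{COU}. Hence $\limsup_N\#\Gamma_\rho/\psi(N)$ tends to $0$ with $\rho$,
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:bad}
If $w$ is finite and $E_1$ or $E_2$ has bad reduction at $w$, then
$\delta_w(N)\ll\sqrt N\log(2N)$. In particular, $\delta_w$ is negligible.
\end{lemma}
\begin{proof}
Isogenous curves have the same type of reduction. If only one of $E_1,E_2$ has
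bad reduction, then $|j(E_1/G)-j_2|_w>1$ for all $G$, and $\delta_w=0$.

Otherwise both curves have Tate parameters $q_1,q_2\in K_w$. These are
multiplicatively independent because the curves are not isogenous. Choose
coprime positive integers $a_0,d_0$ such that $\xi=q_1^{a_0}/q_2^{d_0}$ is a
unit. It is not a root of unity, so the $p$-adic logarithm shows
$|\xi^k-1|_w\gg|k|_w\ge1/k$ for $k\ge1$.

The parameter $q$ of $E_1/G$ satisfies $q^d=q_1^a$ for a factorization $N=ad$.
Each factorization accounts for at most $d$ subgroups. Moreover
$|j(E_1/G)-j_2|_w=|q^{-1}-q_2^{-1}|_w$. Suppose this is less than $1$. Then
$|q|_w=|q_2|_w$, so $(a,d)=(ka_0,kd_0)$ with $N=k^2a_0d_0$. This leaves
$O(\sqrt N)$ subgroups. For each of them
\[
|j(E_1/G)-j_2|_w\ge|q/q_2-1|_w\ge|(q/q_2)^d-1|_w=|\xi^k-1|_w\gg1/k .\qedhere
\]
\end{proof}

Now suppose that both curves have good reduction at $w\mid p$. We attach $W$,
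$\pi$ and $e$ to $F=K_w$ as before, and regard $E_1$ and $E_2$ as elliptic
curves over $W$. Let $\Lambda_1=\Hom_{W/\pi}(E_1,E_2)$ with $Q=\deg$, and
define $n(\gamma)$ as in Lemma \ref{lem:lift}. The next comparison is of a
familiar kind. We include a proof because we must allow $p\mid N$.

\begin{lemma}\label{lem:length}
Every $\gamma\in\Lambda_1$ of degree $N\ge1$ satisfies
$n(\gamma)\le e\,\delta_w'(N)/\log p$. Conversely,
\[
\frac e{\log p}\,\delta_w'(N)\le\sum_{\deg\gamma=N}n(\gamma).
\]
\end{lemma}
\begin{proof}
The finite flat subgroup schemes of order $N$ in $E_1$ are classified by a
finite flat $W$-algebra $B$, see Proposition 6.5.1 and Theorem 6.8.1 of
\cite{KM}. Let $E'$ be the universal quotient of $E_1$ over $B$, and put
$f=j(E')-j_2\in B$. The norm of $f$ is the product of all $j(E_1/G)-j_2$. So
$f$ is not a zero divisor, and $B/f$ has length $e\,\delta_w'(N)/\log p$.

If $\gamma$ lifts to $W/\pi^n$, then the kernel of the lift defines a surjection
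$B/f\to W/\pi^n$. This proves the first claim.

For the second, choose $\nu\in\{3,5\}$ different from $p$. Let $Y$ be the
moduli scheme over $W$ of elliptic curves with a full level $\nu$ structure. It
is a smooth curve, finite and flat over the $j$-line. The divisor of $j-j_2$ on
$Y$ is the sum of the sections $(E_2,\alpha)$, where $\alpha$ runs over the
level structures on $E_2$ up to sign. Indeed, both divisors are flat over $W$
and they agree on the generic fiber.

Let $B'$ be a local factor of $B$. It is strictly Henselian, so we can fix a
level structure on $E'$ over $B'$ and obtain a map $\Spec B'\to Y$. Let
$f_\alpha\in B'$ generate the pull-back of the ideal of the section
$(E_2,\alpha)$. Up to a unit we have $f=\prod_\alpha f_\alpha$ in $B'$. So the
length of $B/f$ is the sum of the lengths of the rings $C=B'/f_\alpha$, taken
over all pairs $(B',\alpha)$.

Suppose $C\ne0$. Over $C$ there is a unique isomorphism $E'\to E_2$ respecting
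the level structures. It yields an isogeny $\gamma_C:E_1\to E_2$ of degree $N$,
with reduction $\gamma\in\Lambda_1$. The scheme of homomorphisms from $E_1$ to
$E_2$ is unramified over $W$, so its completed local ring at $\gamma$ is
$W/\pi^{n(\gamma)}$. Thus $\gamma_C$ comes from $W/\pi^{n(\gamma)}$ by base
change. The surjection $B\to C$ classifies the kernel of $\gamma_C$, and hence
factors through $W/\pi^{n(\gamma)}$. So $C$ has length at most $n(\gamma)$.

Finally, $\gamma$ determines $B'$ through its kernel, and then determines
$\alpha$ by transport of the level structure. So no $\gamma$ occurs twice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
Let $w$ be a finite place of good reduction for both curves. The lattice
$\Lambda_1$ above has rank at most $4$. If the rank is $4$, then
$\Lambda_1\otimes\IZ_q\cong(\mathrm M_2(\IZ_q),\det)$ for $q\ne p$, through the
action on Tate modules. By (\ref{eq:trivial}) and the first part of Lemma
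\ref{lem:length}, the hypotheses of Lemma \ref{lem:lift} hold. The second part
of Lemma \ref{lem:length} then shows that $\delta_w$ is negligible.

Lemmas \ref{lem:arch} and \ref{lem:bad} cover the other places. Hence
$\sum_{w\in S}d_w\delta_w$ is negligible. For $w\notin S$ all $j(E_1/G)-j_2$
are integral, so $\delta_w(N)=\log|\Phi_N(j_1,j_2)|_w^{-1}$. The theorem now
follows from (\ref{eq:global}) and (\ref{eq:sparse}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thin}]
Suppose there were only finitely many such primes. We add them to $S$, together
with the primes of bad reduction. Then $\Phi_N(j_1,j_2)$ is an $S$-unit for all
$N\in\cN$, which contradicts Theorem \ref{thm:ell}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
We have $j=j(E_1/G)$ for a unique cyclic subgroup $G$, say of order $N$.
Serre's open image theorem \cite{Serre} gives $[K(j):K]\gg\psi(N)$. So
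$N\ll X$, and each $N$ accounts for $O(1)$ Galois orbits.

Szpiro and Ullmo \cite{SU} proved $h_F(E_1/G)=(\frac12+o(1))\log N$. Hence
$h(j-j_2)\ge\log N$ for large $N$. If $j-j_2$ is a unit outside $S$, then
\[
\sum_{w\in S}d_w\delta_w(N)\ge[K(j):K]\,h(j-j_2)\gg\psi(N)\log N .
\]
The left side is negligible, so $N$ lies in a sparse set. We conclude by
(\ref{eq:sparse}).
\end{proof}

\section{Proof of Theorem \ref{thm:gspin}}

Here $b\ge3$, so $D(m)=m^{b/2}$ and $\theta=1$. The lattice $L$ is maximal and
isotropic. It therefore splits off a hyperbolic plane and represents every
$m\ge1$.

An embedding $\sigma:K\to\IC$ turns $\cY$ into a complex point. This point is
given by a lattice $L_\sigma$ in the genus of $L$ and a negative definite plane
in $L_\sigma\otimes\IR$. We identify the plane with $\IC$ so that $Q$ becomes
$-|\cdot|^2$, and write $\lambda_\sigma$ for the orthogonal projection onto it.
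Put
\[
A_\sigma(m)=2\sum_{v\in L_\sigma,\ Q(v)=m}\log^+\frac m{|\lambda_\sigma(v)|^2}.
\]
For a prime $\fp$ of $K$ let $I_\fp(m)\ge0$ be the local intersection number of
$\cY$ and $\cZ(m)$. We quote three facts.

\smallskip
(a) As $m\to\infty$,
\begin{equation}\label{eq:global2}
\sum_\fp I_\fp(m)\log\mathrm N\fp+\sum_\sigma A_\sigma(m)\ \asymp\ m^{b/2}\log m .
\end{equation}
This is formula (1.1) of \cite{SSTT} combined with the estimates in its
Sections 3 and 5. Indeed, the height of $\cY$ with respect to the arithmetic
special divisor is $O(m^{b/2})$, by the modularity theorem of Howard and
Madapusi Pera \cite{HMP}. The Green function takes the value
$A_\sigma(m)-|c(m)|\log m+o(m^{b/2}\log m)$ at $\sigma$, where $c(m)$ is a
coefficient of an Eisenstein series of weight $1+b/2$ and $|c(m)|\asymp m^{b/2}$.

\smallskip
(b) Attach $W$ and $\pi$ to $K_\fp$. Let $\Lambda_n$ be the lattice of special
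endomorphisms of $\cY$ over $W/\pi^n$. Then $\Lambda_1$ has rank at most $b+2$,
its quadratic form $Q$ is integral and positive definite, and
\[
I_\fp(m)=\sum_{n\ge1}\#\{v\in\Lambda_n:Q(v)=m\};
\]
see Section 7.1 of \cite{SSTT}. The elements of $\Lambda_n$ are endomorphisms
of an abelian scheme over $W$, reduced modulo $\pi^n$. This is the
Kuga--Satake scheme of $L$, or of an auxiliary lattice that is self-dual at
$p$. Being special can be tested on the closed fiber, see Sections 4.3 and 4.5
of \cite{AGHMP}. So $\Lambda_n$ consists of the elements of $\Lambda_1$ that
lift to $W/\pi^n$ as endomorphisms.

\smallskip
(c) For $\rho\in(0,1]$ let $n_\sigma(m,\rho)$ count the $v\in L_\sigma$ with
$Q(v)=m$ and $|\lambda_\sigma(v)|^2\le\rho m$. Then $n_\sigma(m,1)\ll m^{b/2}$,
and $\limsup_m n_\sigma(m,\rho)/m^{b/2}$ tends to $0$ with $\rho$. This is the
circle method for forms in at least five variables, see \cite{HB} and Section 4
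of \cite{SSTT}. It is applied to a compact part of the quadric $Q=1$ whose
measure tends to $0$ with $\rho$.

\smallskip
All terms on the left of (\ref{eq:global2}) are non-negative. They are finite
because the generic fiber of $\cY$ lies on no special divisor. Hence
\begin{equation}\label{eq:trivial2}
I_\fp(m)\ll m^{b/2}\log(2m)\quad\text{and}\quad A_\sigma(m)\ll m^{b/2}\log(2m)
\end{equation}
for all $m\ge1$.

\begin{lemma}\label{lem:local2}
Each $I_\fp$ and each $A_\sigma$ is negligible.
\end{lemma}
\begin{proof}
By (b) we have $I_\fp(m)=\sum_{Q(v)=m}n(v)$ in the notation of Lemma
\ref{lem:lift}. The bound on $n(v)$ required there follows from
(\ref{eq:trivial2}). So $I_\fp$ is negligible.

Now take $\Lambda=L_\sigma$ and $\lambda=\lambda_\sigma$. The form
$Q+2|\lambda|^2$ is positive definite. A non-zero $v$ with $\lambda(v)=0$ would
place the generic fiber of $\cY$ on $\cZ(Q(v))$. So we are in case (A). If
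$Q(v)=m\ge1$, then $4u(v)\le A_\sigma(m)$. Thus (\ref{eq:trivial2}) implies
(\ref{eq:liouville}), and $P$ is negligible by Lemma \ref{lem:gap}.

We split $A_\sigma(m)$ according to whether $|\lambda(v)|^2$ exceeds $\rho m$.
This gives
\[
A_\sigma(m)\le2n_\sigma(m,1)\log(1/\rho)+(2+8c_1)\,n_\sigma(m,\rho)\log m+4P(m).
\]
Let $\eta>0$. By (c) we can choose $\rho$ so that the first two terms add up to
at most $\eta m^{b/2}\log m$ for large $m$.
\end{proof}

We can now complete the proof of Theorem \ref{thm:gspin}. Suppose that $m$ is
large and that $\cY$ meets $\cZ(m)$ at no prime outside $S$. Then
(\ref{eq:global2}) gives
\[
\sum_{\fp\in S}I_\fp(m)\log\mathrm N\fp+\sum_\sigma A_\sigma(m)\gg m^{b/2}\log m .
\]
By Lemma \ref{lem:local2} the left side is a negligible function of $m$. So $m$
lies in a sparse set, and (\ref{eq:sparse}) leaves $O(\log^*X)$ such $m\le X$.
\qed

\end{document}
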